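\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bb}{\mathbb}
\newcommand{\roi}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Zero-cycles modulo $p^r$ over deeply ramified $p$-adic fields}
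\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of Colliot-Th\'el\`ene predicts that, for a variety $X$ over a finite extension of $\bb Q_p$, the group $\CH_0(X)/p^r$ is finite, or equivalently that it is supported on a curve. We prove that $\CH_0(X)/p^r$ is supported on a curve for every variety over every deeply ramified extension of $\bb Q_p$, such as $\bb Q_p(\mu_{p^\infty})$ or $\bb Q_p^{\rm ab}$. There is no hypothesis on $p$, on the dimension or on the reduction. Resolution of singularities in mixed characteristic is replaced by equivariant alterations and almost purity. As an application, the Iwasawa module of zero-cycles on an arbitrary $p$-adic variety is finitely generated, and $\CH_0(X)/p^r$ has finite image in the cyclotomic tower.
\end{abstract}

\section{Introduction}
Let $K$ be a finite extension of $\bb Q_p$ and $X$ a smooth projective $K$-variety of dimension $d$. Colliot-Th\'el\`ene \cite{CT95} conjectured that the Albanese kernel in $\CH_0(X)$ is the direct sum of a finite group and a divisible group. This contains the following finiteness statement.

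\begin{conjecture}\label{conj}
The group $\CH_0(X)/n$ is finite for every $n\geq1$.
\end{conjecture}

For $n$ prime to $p$ the conjecture was proved by Saito and Sato \cite{SS10} in the presence of a good regular model, and the general case follows by Gabber's alterations (see \cite{CT11}). For $n=p^r$ the results in the literature concern special varieties, for example products of curves under assumptions on their reduction \cite{RS00,GL,GH}.

One general approach to the case $n=p^r$ assumes a smooth or semistable model $\XX$ and uses the cycle class map
$$\CH^d(\XX)/p^r\to H^{2d}(\XX,\mathcal T_r(d))$$
to the cohomology of Sato's $p$-adic \'etale Tate twists \cite{Sa07}. The target is finite, the map is surjective \cite{SS14}, and one would like it to be injective. For smooth $\XX$, L\"uders \cite{Lu24} identified the target with a group of zero-cycles on the thickenings of the special fiber, which ties the question to a conjecture of Kerz, Esnault and Wittenberg \cite[Conj.~10.1]{KEW}. For arbitrary $X$ there is a second difficulty. Such a model is only known to exist after an alteration whose degree may be divisible by $p$, and then the transfer argument gives nothing.

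This article treats arbitrary $X$, but over the fields in which Iwasawa theory takes place. An algebraic extension of $\bb Q_p$ is \emph{deeply ramified} in the sense of Coates and Greenberg \cite{CG96} if its completion is perfectoid. Examples are all algebraic extensions of $\bb Q_p(\mu_{p^\infty})$, of $\bb Q_p(p^{1/p^\infty})$, or of a ramified $\bb Z_p$-extension of a $p$-adic field. Over such fields $\Pic(C)/p$ is already infinite in general for a curve $C$. Over a finite extension of $\bb Q_p$ it is finite, so Conjecture \ref{conj} is equivalent to the assertion that $\CH_0(X)/n$ is supported on a curve. This is the form of the conjecture that makes sense in the limit, and it is our main result. A variety is a separated scheme of finite type over a field.

\begin{theorem}\label{thmA}
Let $K$ be a deeply ramified algebraic extension of $\bb Q_p$ and $X$ a $K$-variety. There is a closed subset $C\subset X$ of dimension at most one such that
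$$\CH_0(C)/p^r\to\CH_0(X)/p^r$$
is surjective for all $r\geq 1$. Equivalently, $\CH_0(X\setminus C)$ is $p$-divisible.
\end{theorem}

Going back to finite extensions of $\bb Q_p$, we obtain the following.

\begin{theorem}\label{thmB}{\rm(Thm.~\ref{thm_iwasawa})}
Let $K$ be a finite extension of $\bb Q_p$ and $X$ a $K$-variety. Let $K_\infty/K$ be a Galois extension whose group $\Sigma$ is a $p$-adic Lie group with infinite inertia subgroup.
\begin{enumerate}
\item The Pontryagin duals of $\CH_0(X_{K_\infty})/p^r$ and of $\CH_0(X_{K_\infty})\otimes\bb Q_p/\bb Z_p$ are finitely generated $\bb Z_p[[\Sigma]]$-modules.
\item The image of $\CH_0(X)/p^r\to\CH_0(X_{K_\infty})/p^r$ is finite.
\end{enumerate}
\end{theorem}

We do not prove Conjecture \ref{conj} itself. By Theorem \ref{thmB}, what remains of its $p$-part is exactly the finiteness of the kernel of the map in (ii).

The proof of Theorem \ref{thmA} runs as follows. We first choose a Galois alteration $X'\to X$ whose zero-cycles all become divisible by $p$ on a dense open subset of $X$. Every general closed point of $X$ is a rational point of a twisted form of $X'$. Almost purity implies that its class depends only on the twist and on its specialisation in a model of $X'$, even when the twist is wildly ramified. There are infinitely many twists, but we construct a single annulus on which all twists with a given specialisation occur. Finitely many of these annuli account for a subgroup of finite index.

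Several ingredients are borrowed. Averaging with an element of trace one and norm close to one goes back to Tate \cite{Ta67}. Lemma \ref{lem_norm_divisors} is a variant of the theorem of Coates and Greenberg that points of formal groups over deeply ramified fields are universal norms. Induction along de Jong's towers of nodal curves \cite{dJ97} follows Berkovich \cite{Be99}. Pulling back multiplication by $p$ on a Jacobian is a classical device. The last step uses tame class field theory over finite fields \cite{SSp00,KS09}.

\section{Curves over deeply ramified fields}\label{sec_curves}
Apart from tilts, valued fields have rank one, characteristic zero and residue characteristic $p$. We write $\roi_M$, $\mm_M$, $k_M$, $\hat M$ and $\Gal_M$ for the valuation ring, its maximal ideal, the residue field, the completion and the absolute Galois group of $M$. A henselian valued field is called deeply ramified if its completion is perfectoid (see \cite[Sec.~6.6]{GR03}). We use the following facts about a perfectoid field $M$ \cite[Sec.~3 and 6]{Sch12}.

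\begin{enumerate}
\item[\bf P1] The field $k_M$ is perfect and $|M^\times|$ is $p$-divisible. Hence $M^\times/(1+\mm_M)$ is uniquely $p$-divisible.
\item[\bf P2] Finite extensions $M'/M$ are perfectoid. If $M'/M$ is Galois with group $P$, then $\mm_M$ kills the cokernel of $\roi_{M'}\otimes_{\roi_M}\roi_{M'}\to\prod_P\roi_{M'}$, $b\otimes c\mapsto(b\sigma(c))_\sigma$.
\item[\bf P3] $M$ and its tilt $M^\flat$ have the same absolute Galois group. Hence $\mathrm{cd}_p(\Gal_M)\leq1$, and continuous homomorphisms out of $\Gal_M$ lift along surjections of profinite groups whose kernel is a finite $p$-group.
\item[\bf P4] The completion of $M(t^{1/p^\infty})$ for the Gauss norm of any radius is perfectoid.
\end{enumerate}

In the situation of {\bf P2}, given $\theta<1$ and $a_\sigma\in\roi_{M'}^\times$ for $\sigma\in P$,
\begin{equation}\label{eq_average}
\text{there is } c\in\roi_{M'}\text{ with }\Big|\sum_\sigma a_\sigma\sigma(c)\Big|>\theta .
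\end{equation}
Indeed, take $\varpi\in\mm_M$ with $|\varpi|>\theta$ and a tensor $\sum b_i\otimes c_i$ mapping to $(\varpi,0,\dots,0)$. Then $\sum_ib_i\sum_\sigma a_\sigma\sigma(c_i)=\varpi a_1$, so one of the $c_i$ will do.

\begin{lemma}\label{lem_norm_units}
Let $M'/M$ be as in {\bf P2}, let $R$ be a Banach $M$-algebra and $h\in R$ with $\|h\|<1$. Then $1+h$ is the norm of an element $1+cx\in R\otimes_MM'$ with $c\in M'$, $x\in R$ and $|c|\,\|x\|<1$.
\end{lemma}
\begin{proof}
By \eqref{eq_average} there is $c$ of trace one with $|c|^2\|h\|<1$; necessarily $|c|\geq1$. We have $N(1+cx)=1+x+\sum_{i\geq2}e_ix^i$ with $|e_i|\leq|c|^i$. The map $x\mapsto h-\sum_{i\geq2}e_ix^i$ is a contraction of the ball $\|x\|\leq\|h\|$, and we take its fixed point.
\end{proof}

Analytic spaces are understood in the sense of Berkovich. For the local structure of analytic curves and the slope formula we refer to \cite[Ch.~4]{Be90} and \cite{BPR}. An open disc is a copy of $\{|w|<1\}$ and an open annulus is a copy of $\{r_1<|w|<r_2\}$.

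\begin{lemma}\label{lem_discs}
Let $M$ be perfectoid and $M'/M$ finite Galois with group a $p$-group $P$. Let $W$ be an $M$-analytic curve such that $W_{M'}$ is an open disc or an open annulus. Then every compact subset of $W$ lies in the interior of an affinoid domain which is isomorphic to an affinoid domain of $\bb P^{1,\an}_M$ and has infinitely many $M$-points.
\end{lemma}
\begin{proof}
Let $w$ be a coordinate on $W_{M'}$. The group $P$ acts semilinearly on functions.

Suppose that $W_{M'}$ is a disc. Then $\sigma w=b_\sigma+a_\sigma w+\cdots$ has integral coefficients, with $|b_\sigma|<1$ and $|a_\sigma|=1$. For $\rho\in|M'^\times|$ with $\max|b_\sigma|<\rho<1$, the closed disc $B=\{|w|\leq\rho\}$ is $P$-stable and $\|\sigma w-a_\sigma w\|_B\leq\theta\rho$ for some $\theta<1$. Choose $c$ as in \eqref{eq_average} and put $\lambda=\sum a_\sigma\sigma(c)$. The invariant function $s=\sum_\sigma\sigma(cw)$ satisfies $\|s-\lambda w\|_B<|\lambda|\rho$, so it is a coordinate on $B$. Thus $B/P$ is a closed disc over $M$.

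Suppose that $W_{M'}$ is an annulus. It is exhausted by $P$-stable closed annuli $B$. If $P$ preserves both ends, then $\sigma w=a_\sigma w(1+h_\sigma)$ with $|a_\sigma|=1$ and $\|h_\sigma\|_B\leq\theta<1$. The same formula defines an invariant function $s=\lambda w(1+h)$ with $\|h\|_B<1$. Hence $B/P$ is a closed annulus over $M$. It has infinitely many $M$-points because $|M^\times|$ is dense.

Otherwise $p=2$ and the ends are preserved by a subgroup $P_0$ of index two, with fixed field $M_0$. By the previous case $B/P_0$ is a closed annulus over $M_0$, with coordinate $s$ say. If $\tau$ generates $P/P_0$, then $s\cdot\tau s=a(1+h)$ with $a\in M_0^\times$ and $\|h\|<1$. The class of $a$ in $M_0^\times/(1+\mm_{M_0})$ is $\tau$-invariant, and by {\bf P1} so is its unique square root. Dividing $s$ by a representative of this root, we may assume $a=1$. Then $h$ is invariant, and by Lemma \ref{lem_norm_units} we may further modify $s$ so that $s\cdot\tau s=1$. Now $s$ identifies $B/P$ with a domain $\{\rho^{-1}\leq|s|\leq\rho\}$ in the norm one torus of $M_0/M$. This domain contains all $M$-points of the torus, and the torus is open in $\bb P^1_M$.
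\end{proof}

\subsection{Divisors modulo $p$}
For the rest of the section, $L$ is a deeply ramified algebraic extension of $\bb Q_p$ such that $\Gal_L$ is a pro-$p$ group. Its value group is countable and divisible. Let $C$ be a connected smooth projective curve over $L$ and $C^\an$ the analytification of $C_{\hat L}$. Points of $C^\an$ of type $2$ induce pairwise inequivalent absolute values on $L(C)$, so weak approximation holds at finite sets of them.

Call an open subset $V\subset C^\an$ \emph{simple} if its boundary $\partial V$ is a finite set of points of type $2$. For $g\in L(C)^\times$ let $\dv_V(g)$ be the part of $\dv(g)$ which lies in $V$.

\begin{lemma}\label{lem_power}
If $V$ is simple and $g$ is a $p$-th power in $\HH(\eta)$ for all $\eta\in\partial V$, then $\dv_V(g)\in p\Pic(C)$.
\end{lemma}
\begin{proof}
The function $g$ is the $p$-th power of an invertible function on an open neighbourhood $B$ of $\partial V$. The line bundle of $\dv_V(g)$ is trivial on $V\cup B$ and on $(C^\an\setminus V)\cup B$, with transition function $g$. So its class comes from $H^1(C^\an,\mathcal F)$, where $\mathcal F$ is the image of $p\colon\roi^\times\to\roi^\times$ on the topological space $C^\an$. This space has cohomological dimension one \cite[Prop.~1.2.18]{Be93}, so $H^1(C^\an,\roi^\times)\to H^1(C^\an,\mathcal F)$ is surjective. By GAGA the class lies in $p\Pic(C_{\hat L})$. Finally $\Pic(C)/p\to\Pic(C_{\hat L})/p$ is injective, since both groups embed into $H^2_{\text{\'et}}(C,\mu_p)=H^2_{\text{\'et}}(C_{\hat L},\mu_p)$.
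\end{proof}

\begin{lemma}\label{lem_norm_divisors}
Let $V$ be simple and suppose that $g\in\HH(\eta)^{\times p}(1+\mm_{\HH(\eta)})$ for all $\eta\in\partial V$. Then for every finite Galois extension $L'/L$, the divisor $\dv_V(g)$ is congruent modulo $p\Pic(C)$ to the push-forward of a divisor on $C_{L'}$ supported above $V$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_norm_units} for $R=\HH(\eta)$ and weak approximation, there is a rational function $g'$ on $C_{L'}$ such that $g/N(g')$ is a $p$-th power in $\HH(\eta)$ for all $\eta\in\partial V$. Apply Lemma \ref{lem_power} to $g/N(g')$.
\end{proof}

\begin{definition}
Let $y_0,y_1\in C(L)$. A \emph{path} from $y_0$ to $y_1$ is a function $s\in L(C)$ with $s(y_0)=0$ and $s(y_1)=\infty$ which maps an open subset of $C^\an$ containing $y_0$ and $y_1$ isomorphically onto an open neighbourhood of the arc $[0,\infty]\subset\bb P^{1,\an}$. The corresponding arc from $y_0$ to $y_1$ is the \emph{segment} of the path.
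\end{definition}

\begin{lemma}\label{lem_paths}
Let $L'/L$ be a finite Galois extension.
\begin{enumerate}
\item Let $W\subset C^\an$ be open and become an open disc or annulus over a finite extension. Any two distinct points $y_0,y_1\in C(L)\cap W$ are joined by a path whose segment lies in $W$.
\item If $y_0$ and $y_1$ are joined by a path, then $[y_0]-[y_1]$ lies in the image of the push-forward $\Pic(C_{L'})/p\to\Pic(C)/p$.
\item Let $A\subset C^\an$ be an open annulus with a coordinate $t\in L(C)$. A divisor of degree zero supported in $A$ is congruent modulo $p\Pic(C)$ to the push-forward of a divisor on $C_{L'}$ supported above $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{lem_discs}, a neighbourhood of the arc from $y_0$ to $y_1$ in $W$ has an analytic open immersion $s_1$ into $\bb P^{1,\an}$, which we normalise by $s_1(y_0)=0$ and $s_1(y_1)=\infty$. Choose $s_0\in L(C)$ with a simple zero at $y_0$ and a simple pole at $y_1$. On a small affinoid neighbourhood $B$ of the arc, $s_1/s_0$ is invertible. By Runge's theorem it is a uniform limit of functions $u\in L(C)$ without poles on $B$. So $s=s_0u=s_1(1+h)$ with $\|h\|_B$ as small as we wish, and then $s$ is still an open immersion near the arc.

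(ii) Choose a simple open neighbourhood $V$ of the segment whose closure lies in the domain on which $s$ is an open immersion. Then $\dv_V(s)=[y_0]-[y_1]$. If $\eta\in\partial V$, then $s(\eta)\notin[0,\infty]$, so a geometric point above $s(\eta)$ lies in a disc $\{|s-a|<|a|\}$. Thus $s=cu$ in $\HH(\eta)$, where $c\in L^\times$ and $u$ is a unit whose residue is algebraic over the perfect field $k_L$. Both factors lie in $\HH(\eta)^{\times p}(1+\mm_{\HH(\eta)})$, and Lemma \ref{lem_norm_divisors} applies.

(iii) Let the divisor be $\sum n_i[y_i]$ and put $g=\prod f_i(t)^{n_i}$, where $f_i$ is the monic minimal polynomial of $t(y_i)$. Let $V$ be a simple, relatively compact subannulus of $A$ containing the $y_i$. At the outer boundary point of $V$ we have $g\in1+\mm$, because the degree is zero. At the inner one we have $g\in L^\times(1+\mm)$. Apply {\bf P1} and Lemma \ref{lem_norm_divisors}.
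\end{proof}

Let $\eta\in C^\an$ be of type $2$. The residue field of $\HH(\eta)$ is the function field of a connected smooth projective curve $\Gamma$ over $k_L$. Choose $t\in L(C)$ which is a unit at $\eta$ with transcendental residue $\bar t$, and put
$$e(\eta)=[\HH(\eta):\widehat{L(t)}]\big/[k_L(\Gamma):k_L(\bar t)].$$
The point $\eta$ has a basis of simple neighbourhoods $V$ for which the connected components $V_\gamma$ of $V\setminus\{\eta\}$ are indexed by the closed points $\gamma\in\Gamma$, and for which the same holds at each point above $\eta$ after extending scalars to $\bb C_p$. We only use such neighbourhoods.

\begin{lemma}\label{lem_reciprocity}
Let $\bar g\in k_L(\Gamma)^\times$. There are divisors $D_\gamma$ on $C$, supported in $V_\gamma$ and almost all zero, such that
$$\sum_\gamma D_\gamma\in p\Pic(C),\qquad \deg_LD_\gamma=e(\eta)\,[k(\gamma):k_L]\,\ord_\gamma(\bar g).$$
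\end{lemma}
\begin{proof}
By weak approximation choose $g\in L(C)^\times$ with residue $\bar g$ at $\eta$ which is so close to $1$ at the points of $\partial V$ that it is a $p$-th power there. Let $D_\gamma$ be the part of $\dv(g)$ in $V_\gamma$. The first assertion is Lemma \ref{lem_power}.

Let $\eta_i$ be the points above $\eta$ over $\bb C_p$, with residue curves $\Gamma_i$. The Gauss valuation on $\bb C_p(t)$ is defectless \cite[5.3.2]{BGR} and has divisible value group. Hence $\sum_i[\bar k_L(\Gamma_i):\bar k_L(\bar t)]=[\HH(\eta):\widehat{L(t)}]$. Since $\Gal_L$ permutes the $\eta_i$ transitively, the map $\coprod\Gamma_i\to\Gamma\otimes\bar k_L$ has constant degree $e(\eta)$. The function $|g|$ is constant near $\partial V$. By the slope formula, the part of $\dv(g)$ in the component belonging to a point $\gamma'\in\Gamma_i$ has degree $\ord_{\gamma'}(\bar g)$. Summing over the $\gamma'$ above $\gamma$ gives the formula.
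\end{proof}

\section{General reductions}\label{sec_reductions}
We begin with a cover which kills zero-cycles modulo $p$. Its construction works over any field of characteristic zero.

\begin{lemma}\label{lem_cover}
Let $X$ be an integral variety of dimension $d\geq1$ in characteristic zero. There are a dense open $U\subset X$ and a connected finite \'etale cover $U_1\to U$ such that the push-forward $\CH_0(U_1)\to\CH_0(U)/p$ is zero.
\end{lemma}
\begin{proof}
The assertion is birational. We may therefore assume that $X\to B$ is a smooth projective curve with geometrically connected fibers over a smooth variety $B$, and that there is a $B$-morphism $s\colon B'\to X$ with $B'\to B$ finite \'etale and surjective. Let $J\to B'$ be the Jacobian of $X_{B'}$, and let
$$X_1=\{(x,a)\in X_{B'}\times_{B'}J\;:\;[x]-[s]=pa\}.$$
This is a finite \'etale cover of $X$. Let $(x,a)$ be a closed point with residue field $E$, and $X_E$ the corresponding fiber. Since $X_E$ has a rational point, $J(E)=\Pic^0(X_E)$, so $[x]\equiv[s]$ in $\Pic(X_E)/p$. Pushing forward to $X$ and restricting to $U=X\setminus s(B')$ gives zero. Take for $U_1$ a component of the preimage of $U$.
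\end{proof}

\begin{definition}\label{def_tower}
Let $K'/K$ be a finite Galois extension of algebraic extensions of $\bb Q_p$, and $G$ a finite group with a surjection $G\to\Gal(K'/K)$. A \emph{$G$-tower} is a $G$-equivariant sequence of integral schemes
$$\XX_d\xrightarrow{f_d}\XX_{d-1}\to\dots\xrightarrow{f_1}\XX_0=\Spec\roi_{K'},$$
with $G$ acting faithfully on $\XX_d$, together with $G$-stable dense opens $X_i^\circ$ of the generic fibers $X_i$, such that:
\begin{enumerate}
\item $f_i$ is projective and flat, and its fibers are geometrically connected curves whose only singularities are rational nodes with rational tangents;
\item $f_i$ is smooth over $X_{i-1}^\circ$, and $X_i^\circ$ is the complement of finitely many sections in $f_i^{-1}(X_{i-1}^\circ)$.
\end{enumerate}
\end{definition}

We use de Jong's theorem on pluri nodal fibrations \cite[Thm.~5.9]{dJ97} in the following form. \emph{Let $X$ be a geometrically integral $K$-variety of dimension $d\geq1$ and $F_1/K(X)$ a finite Galois extension. Then there is a $G$-tower, for some $K'$ and $G$, whose function field $F'$ contains $F_1$ and satisfies $F'^G=K(X)$.} For $K$ finite over $\bb Q_p$, apply the cited theorem to the normalisation in $F_1$ of a projective $\roi_K$-model of $K(X)$, over the ring of integers of the field of constants of $F_1$, and normalise the base. For general $K$, descend $X$ and $F_1$ to a finite subextension $K_0$, take a tower over some $K_0'/K_0$, and base change it to $K'=KK_0'$. The group is replaced by the subgroup acting trivially on $K\cap K_0'$.

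The next section is devoted to the following statement.

\begin{theorem}\label{thm_tower}
Let $K/\bb Q_p$ be algebraic and deeply ramified, with $\Gal_K$ a pro-$p$ group. Consider a $G$-tower in which $G$ is a $p$-group. Put $X'=X_d$ and $X=X'/G$. Let $U\subset X$ be a dense open subset whose preimage $U'$ is contained in $X_d^\circ$ and is a $G$-torsor over $U$. Then
$$Q=\mathrm{coker}\big(\CH_0(U')\to\CH_0(U)/p\big)$$
is generated by the closed points of a closed subset of $U$ of dimension at most one.
\end{theorem}

\begin{proposition}\label{prop_reduction}
Theorem \ref{thm_tower} implies Theorem \ref{thmA}.
\end{proposition}
\begin{proof}
By the localisation sequence we have to find $C$ with $\CH_0(X\setminus C)/p=0$. Let $K_1$ be the fixed field of a Sylow pro-$p$ subgroup of $\Gal_K$. It is deeply ramified. Base change to $K_1$ is injective on $\CH_0/p$ by a transfer argument, and a curve in $X_{K_1}$ is contained in one defined over $K$. So we may assume that $\Gal_K$ is pro-$p$.

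We argue by induction on $d=\dim X$, for all such $K$, the case $d\leq1$ being trivial. By localisation and induction the statement is unaffected by removing or adding closed subsets of dimension $<d$. After replacing $K$ by a field of constants, we may therefore assume that $X$ is geometrically integral.

Choose $U_1\to U$ as in Lemma \ref{lem_cover} and a $G$-tower whose function field contains that of $U_1$. After shrinking $U$, there is a $G$-stable open $U'\subset X_d^\circ$ which is a $G$-torsor over $U$ and maps to $U_1$. Then $\CH_0(U')\to\CH_0(U)/p$ is zero. A Sylow $p$-subgroup $P\subset G$ still surjects onto the $p$-group $\Gal(K'/K)$. Since $U'/P\to U$ has degree prime to $p$, we get a surjection
$$\mathrm{coker}\big(\CH_0(U')\to\CH_0(U'/P)/p\big)\to\CH_0(U)/p .$$
Now apply Theorem \ref{thm_tower} to $P$.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}
Throughout this section we are in the situation of Theorem \ref{thm_tower}. Let $k$ be the residue field of $K$, let $Y$ be the special fiber of $\XX_d$, and let $Z=Y/G$. Fix $K'\subset\bar K$ and put
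$$G_0=\ker\big(G\to\Gal(K'/K)\big),\qquad \Pi=G\times_{\Gal(K'/K)}\Gal_K .$$
Thus $\Pi$ is a pro-$p$ group, an extension of $\Gal_K$ by $G_0$. Geometric points of $X'$ and $Y$ are taken over $K'$ and $k_{K'}$ respectively. The group $\Pi$ acts on $X'(\bar K)$ and $Y(\bar k)$, compatibly with specialisation. Its orbits in $U'(\bar K)$ are the closed points of $U$, and its orbits in $Y(\bar k)$ are the closed points of $Z$. For $z\in Y(\bar k)$ let $\Pi_z$ be the stabiliser. It is an extension
$$1\to G_z\to\Pi_z\to\Gal_{L_z}\to1,$$
where $G_z\subset G_0$ and $L_z/K$ is finite.

A \emph{twist} is a closed subgroup $H\subset\Pi$ which maps isomorphically onto an open subgroup $\Gal_{L_H}$ of $\Gal_K$. By Galois descent it defines forms $X_i^H\supset X_i^{\circ H}$ over $L_H$ of the varieties in the tower, with $X_d^H(L_H)=X'(\bar K)^H$. There is a finite morphism $X_d^H\to X$, hence a map $\CH_0(X_d^H)\to Q$, and we call the image of a zero-cycle its \emph{class}. Over a sufficiently large finite extension $L'/L_H$ the form becomes $X'\otimes_{K'}L'$, compatibly with the maps to $X$. Therefore
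\begin{equation}\label{eq_norms_vanish}
\text{push-forwards of zero-cycles from }X_d^H\otimes L'\text{ have class zero.}
\end{equation}

\subsection{Points with a given specialisation}
Let $E$ be a henselian valued extension of $K$, with $\bar K\subset\bar E$. A continuous lift $\rho\colon\Gal_E\to\Pi$ of $\Gal_E\to\Gal_K$ defines twisted actions of $\Gal_E$ on $X'(\bar E)$ and $Y(\bar k_E)$: an element $\tau$ acts by its usual action followed by the $G$-component of $\rho(\tau)$.

\begin{lemma}\label{lem_points}
If $E$ is deeply ramified, every point $z\in Y(\bar k_E)$ fixed by the twisted action is the specialisation of a fixed point of $U'(\bar E)$.
\end{lemma}
\begin{proof}
Let $M=\hat E$ and let $M'$ be the fixed field of the kernel of $\Gal_M\to G$. It contains $K'$, the group $\Gal(M'/M)$ is a $p$-group, and $z$ is rational over the perfect field $k_{M'}$. Let $z_i$ be the image of $z$ in $\XX_i$.

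Suppose that we have a fixed point $x_{i-1}\in X_{i-1}^\circ(M')$ specialising to $z_{i-1}$. Pulling back $f_i$ along its extension to $\roi_{M'}$ gives a nodal curve over $\roi_{M'}$ with smooth generic fiber. On it $z_i$ is a rational smooth point or a split node. Its formal fiber is thus an open disc or annulus (see \cite[Prop.~2.2, 2.3]{BL85}), and it is stable under the twisted action. By Lemma \ref{lem_discs} it contains infinitely many fixed $M'$-points, so one of them lies in $X_i^\circ$.

By induction we obtain an $M$-point of the twisted form of the smooth irreducible variety $X_d^\circ$ which specialises to $z$. This is an open condition on $M$-points. Since $E$ is henselian, the point can be approximated by $E$-points of the twisted form of $U'$.
\end{proof}

\begin{proposition}\label{prop_connected}
Let $H$ be a twist and $z\in Y(\bar k)^H$. All points of $X_d^{\circ H}(L_H)$ specialising to $z$ have the same class in $Q$.
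\end{proposition}
\begin{proof}
Put $L=L_H$. Let $T_i\subset(X_i^{\circ H})^\an$ be the open set of points specialising to the image $z_i$ of $z$. As in the proof of Lemma \ref{lem_points}, each fiber of $T_i\to T_{i-1}$ is obtained by deleting finitely many classical points from a curve which becomes an open disc or annulus over a finite Galois $p$-extension.

A \emph{path in $T_i$} is a path $s$ from $y_0$ to $y_1$ on some $L$-curve $C$, together with an $L$-morphism $f\colon C\to X_i^H$ which maps its segment into $T_i$. We say that it joins $f(y_0)$ and $f(y_1)$. By Lemma \ref{lem_paths}(ii) and \eqref{eq_norms_vanish}, points joined by a path in $T_d$ have the same class. So it suffices to prove, by induction on $i$, that any two $L$-points of $T_i$ are joined by a chain of paths in $T_i$.

For points in the same fiber over $T_{i-1}$ this is Lemma \ref{lem_paths}(i). It remains to show that, given a path $(C,s,f)$ in $T_{i-1}$, some $L$-point of $T_i$ over $f(y_0)$ is joined by a chain to some $L$-point over $f(y_1)$.

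For a power $q$ of $p$, let $C_q\to C$ be the curve with function field $L(C)(s^{1/q})$. The function $s^{1/q}$ is a path on $C_q$ whose segment maps homeomorphically to that of $s$, and it joins the same points of $T_{i-1}$. Let $\eta$ be an interior point of the segment. The union over $q$ of the henselisations of $L(C_q)$ at $\eta$ is deeply ramified by {\bf P4}. By Lemma \ref{lem_discs}, the fiber of $T_i$ over $f(\eta)$ has a point over the completion of this union. By approximation it has a point over the henselisation of some $L(C_q)$. Hence there are a finite morphism of curves $C_\eta\to C_q$ and a lift $C_\eta\to X_i^H$ of $f$, such that an open subset of $C_\eta^\an$ maps into $T_i$ and maps isomorphically onto a neighbourhood of $\eta$ (see \cite[Thm.~3.4.1]{Be93}). The same holds at the two end points with $q=1$, because the fibers there have $L$-points and $f_i$ is smooth.

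This property persists when $q$ is increased. Since the segment is compact, one $q$ works at all of its points, and we replace $C$ by $C_q$. We then have connected open sets $V_1\ni y_0,V_2,\dots,V_m\ni y_1$, on which $s$ is an open immersion, with $V_j\cap V_{j+1}$ meeting the segment, and with lifts $\varphi_j\colon V_j\to T_i$ coming from curves $C_j$ as above. Each $V_j\cap V_{j+1}$ contains an open annulus with coordinate $s$, hence an $L$-point $c_j$. Put $c_0=y_0$ and $c_m=y_1$. As $V_j$ is connected, it contains the arc from $c_{j-1}$ to $c_j$. So if these points are distinct, a M\"obius transform of $s$ is a path on $C_j$ joining $\varphi_j(c_{j-1})$ and $\varphi_j(c_j)$ in $T_i$. Finally $\varphi_j(c_j)$ and $\varphi_{j+1}(c_j)$ lie in the same fiber. This gives the chain.
\end{proof}

By Lemma \ref{lem_points} and Proposition \ref{prop_connected}, a twist $H\subset\Pi_z$ determines a class $\cl{H,z}\in Q$. It is invariant under simultaneous conjugation of $H$ and translation of $z$ by $\Pi$, and
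\begin{equation}\label{eq_index}
\cl{H',z}=[H:H']\,\cl{H,z}\quad\text{for }H'\subset H\text{ open.}
\end{equation}
If $x\in U'(\bar K)$ has stabiliser $H$ and specialisation $z$, then $H$ is a twist. The closed point of $U$ below $x$ has residue field $L_H$ and class $\cl{H,z}$. Thus $Q$ is the sum of the subgroups $Q_z$ generated by the $\cl{H,z}$ with $H\subset\Pi_z$. Put
$$Q_z^0=\Big\{\sum n_j\cl{H_j,z}\;:\;\sum n_j[L_{H_j}:K]=0\Big\},\qquad Q^0=\sum_zQ_z^0 .$$
We shall show that $Q^0$ is supported on a curve and that $Q/Q^0$ is finite.

\subsection{Moving the specialisation}
Let $L/K$ be finite and $\Gamma$ a connected smooth projective curve over $k_L$. Choose a separating element $\bar t$ of $k_L(\Gamma)$. Let $L(t)^h$ be the henselisation of $L(t)$ for the Gauss norm of radius one, and $E_\Gamma$ its unramified extension with residue field $k_L(\Gamma)$.

Let $E/E_\Gamma$ be an extension of finite degree $e$ with the same residue field. Then $E(t^{1/p^\infty})$ is deeply ramified, and $E(t^{1/q})$ has residue field $k_L(\Gamma)^{1/q}$. A point of a projective $L$-variety with values in $E(t^{1/p^\infty})$ comes from a morphism on a curve $C$, with a point $\eta\in C^\an$ of type $2$ at which the henselisation of $L(C)$ is some $E(t^{1/q})$. Here $e(\eta)=e$. The residue curve of $\eta$ has the same closed points and residue fields as $\Gamma$, and $\bar g^{1/q}$ has the same orders on it as $\bar g\in k_L(\Gamma)^\times$ has on $\Gamma$. We can therefore apply Lemma \ref{lem_reciprocity} to $\eta$ and to functions on $\Gamma$.

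Suppose moreover that the point specialises, in a projective model, to the generic point of a morphism from $\Gamma$ to the special fiber. Then for small $V$, all points of $V_\gamma$ specialise to the image of $\gamma$. One sees this by choosing, after a finite extension of $L$, a semistable model of $C$ which maps to the given model and has the points above $\eta$ among its vertices.

\begin{lemma}\label{lem_move}
Let $S\subset G_0$ be a subgroup and let $z,z_0$ lie in the same connected component of the fixed locus $(Y\otimes_{k_{K'}}\bar k)^S$. There is a finite extension $L'/K'$ such that $z$ and $z_0$ are fixed by $S\times\Gal_{L'}$ and $\cl{H,z}=\cl{H,z_0}$ for all twists $H\subset S\times\Gal_{L'}$.
\end{lemma}
\begin{proof}
Joining $z$ and $z_0$ by a chain of curves, we may assume that they are the images of points $\gamma_1,\gamma_0$ under a morphism $\Gamma\to Y^S$ from a connected smooth projective curve over $\bar k$. Since $\Pic^0(\Gamma)$ is divisible, there is a function $\bar g$ with $\dv(\bar g)\equiv[\gamma_1]-[\gamma_0]\pmod p$. Choose $L'$ so that all these data are defined over $k_{L'}$.

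Let $H\subset S\times\Gal_{L'}$ be a twist, put $L=L_H$, and regard $\Gamma$ as a curve over $k_L$. Put $E_\infty=E_\Gamma(t^{1/p^\infty})$ and let $\rho$ be the composite $\Gal_{E_\infty}\to\Gal_L\cong H$. The point of $Y$ given by the generic point of $\Gamma$ is fixed by the twisted action. Lemma \ref{lem_points} lifts it to an $E_\infty$-point of $X_d^{\circ H}$. We obtain $C\to X_d^H$ and $\eta$ as above, with $e(\eta)=1$. Choose $V$ small and mapping into $X_d^{\circ H}$, and let $D_\gamma$ be as in Lemma \ref{lem_reciprocity}.

For a closed point $\gamma\in\Gamma$, let $H_\gamma\subset H$ be the stabiliser of a geometric point above $\gamma$, and $z_\gamma\in Y(\bar k)$ the image of this geometric point. By \eqref{eq_index}, a closed point $y\in V_\gamma$ has class $\frac{[L(y):L]}{[k(\gamma):k_L]}\cl{H_\gamma,z_\gamma}$. So $D_\gamma$ has class $\ord_\gamma(\bar g)\cl{H_\gamma,z_\gamma}$. These classes sum to zero and $pQ=0$. Hence $\cl{H,z}-\cl{H,z_0}=0$.
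\end{proof}

\subsection{An annulus which carries all twists}
\begin{proposition}\label{prop_versal}
Let $z\in Y(\bar k)$ and $L=L_z$. There are a smooth projective $L$-curve $C_z$, a $K$-morphism $C_z\to X$ and an open annulus $A\subset C_z^\an$ with a coordinate in $L(C_z)$, such that:
\begin{enumerate}
\item every closed point $y\in A$ has class $\cl{H,z}$ for some twist $H\subset\Pi_z$ with $L_H\cong L(y)$ over $L$;
\item for every twist $H\subset\Pi_z$ there is an $L_H$-point of $A$ whose push-forward has class $\cl{H,z}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a positive real number $r\notin|L^\times|$. Let $E_q$ be the henselisation of $L(t^{1/q})$ for the Gauss norm with $|t|=r$, and let $E_\infty=\bigcup E_q$. This field is deeply ramified. Its completion consists of the series $\sum_{i\in\bb Z[1/p]}a_it^i$ with $a_i\in\hat L$ and $|a_i|r^i\to0$, and its tilt has the same description over $\hat L^\flat$. The map $\Gal_{E_\infty}\to\Gal_L$ is surjective.

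\emph{Step 1: $H^1(L,\bb F_p)$ has infinite codimension in $H^1(E_\infty,\bb F_p)$.} We use Artin--Schreier theory in the tilt. For each $j>0$ prime to $p$ choose $a_j\in\hat L^\flat$ with $|a_j|r^j>1$. Suppose that $x^p-x$ is the sum of a constant and an $\bb F_p$-linear combination of the $a_jt^j$, in which $a_jt^j$ occurs with coefficient $c\neq0$. Let $x_n$ be the coefficient of $t^{jp^n}$ in $x$, for $n\in\bb Z$. Then $x_n=x_{n-1}^p$ for $n\neq0$, and $x_{-1}^p-x_0=ca_j$. Convergence for $n\to-\infty$ forces $x_{-1}=0$. So $x_0=-ca_j$, and the terms with $n\to+\infty$ are unbounded, a contradiction.

\emph{Step 2: there is a surjection $\rho\colon\Gal_{E_\infty}\to\Pi_z$ over $\Gal_L$.} The subspace $H^1(L,\bb F_p)$ has finite codimension in $H^1(\Pi_z,\bb F_p)$. By Step 1 its inclusion into $H^1(E_\infty,\bb F_p)$ extends to an injection of $H^1(\Pi_z,\bb F_p)$. Dually we get a surjection $\Gal_{E_\infty}\to\Pi_z/\Phi$, where $\Phi$ is the Frattini subgroup. It is compatible with the map to $\Gal_L$, so together they define a homomorphism to $\Pi_z/(\Phi\cap G_z)$. By {\bf P3} this lifts to $\Pi_z$. The lift is surjective since it is so modulo $\Phi$.

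\emph{Step 3: the annulus.} By Lemma \ref{lem_points} there is a point $x\in U'(\bar E_\infty)$ which is fixed by the action twisted by $\rho$ and specialises to $z$. For large $q$ its image in $U$ is rational over $E_q$. Then $\Gal_{E_q}$ acts on the $G$-orbit of $x$ through a homomorphism to $\Pi$ extending $\rho$. This homomorphism takes values in $\Pi_z$, as $x$ specialises to $z$, and it is onto $\Pi_z$.

The image of $x$ is defined over a finite extension of $L(t^{1/q})$ inside $E_q$. Let $C_z$ be the corresponding curve and $\eta\in C_z^\an$ the corresponding point of type $3$. The function $t^{1/q}$ is an open immersion near $\eta$. So $\eta$ has a basis of neighbourhoods which are annuli $A=\{r_1<|t|<r_2\}$, and we take $A$ mapping into $U$. Over $\bb C_p$, the pull-back of $U'\to U$ to $A$ gives a $G_0$-torsor, with an action of the preimage of $\Gal_L$ in $\Pi$. On it $x$ defines a point $\eta'$ of type $3$ above $\eta$ which is fixed by $\Pi_z$ and specialises to $z$.

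Let $A'$ be the connected component containing $\eta'$. It is $\Pi_z$-stable and surjects onto $A$. The point $\eta'$ has a neighbourhood which is an open annulus and specialises to $z$. If $w$ is a coordinate on it, then $|t|=|cw^m|$ there for a constant $c$, and $m\neq0$ because $r\notin|\bb C_p^\times|$. Hence, for $r_1,r_2$ close to $r$, the component $A'$ is a subannulus of this neighbourhood.

A closed point of $A$ lifts to a point of $A'$, whose image in $U'(\bar K)$ specialises to $z$ and whose stabiliser is a twist in $\Pi_z$. This proves (i). A twist $H\subset\Pi_z$ defines a form of $A'$ over $\hat L_H$, which is open in an algebraic curve over $L_H$ mapping to $X_d^H$. It becomes an annulus over a finite extension. By Lemma \ref{lem_discs} and approximation it has an $L_H$-point. The image of this point in $X_d^{\circ H}(L_H)$ specialises to $z$, which proves (ii).
\end{proof}

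\begin{proposition}\label{prop_Q0}
There are finitely many points $z_0\in Y(\bar k)$ such that $Q^0$ is contained in the sum of the images of the groups $\CH_0(C_{z_0})$.
\end{proposition}
\begin{proof}
For each subgroup $S\subset G_0$ choose one point $z_0$ in each connected component of $(Y\otimes_{k_{K'}}\bar k)^S$. By Proposition \ref{prop_versal}(ii), $Q_{z_0}$ is contained in the image of $\CH_0(C_{z_0})$. Given $z$, let $z_0$ be the chosen point in its component for $S=G_z$. We claim that $Q_z^0\subset Q_{z_0}$.

Let $L'$ be a finite Galois extension of $K$ containing $L_z$ and the field of Lemma \ref{lem_move}. By Proposition \ref{prop_versal}(ii), an element of $Q_z^0$ is the class of a divisor of degree zero on $C_z$ supported in $A$. By Lemma \ref{lem_paths}(iii), it is also the class of the push-forward of a divisor on $C_z\otimes L'$ supported above $A$. By Proposition \ref{prop_versal}(i) and \eqref{eq_index}, it is therefore a linear combination of classes $\cl{H,z}$ with $L_H\supset L'$. Such an $H$ lies in $\Pi_z\cap(G_0\times\Gal_{L'})=G_z\times\Gal_{L'}$. So $\cl{H,z}=\cl{H,z_0}$ by Lemma \ref{lem_move}.
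\end{proof}

\subsection{The tame quotient}
For a smooth connected variety $W$ over $k$, let $C^t(W)$ be the quotient of the group of zero-cycles by the following relations. Take a connected smooth projective curve $\Gamma$, a dense open $\Gamma^\circ$ with a finite morphism to $W$, and a function $\bar g$ equal to $1$ on $\Gamma\setminus\Gamma^\circ$. The relation is the push-forward of $\dv(\bar g)$.

If $k$ is finite, the reciprocity map identifies the degree zero part of $C^t(W)$ with the geometric part of the abelianised tame fundamental group of $W$, which is finite (\cite[Thm.~8.3]{KS09}, following \cite{SSp00} and work of Wiesend). In particular $C^t(W)/p$ is finite. Its order stays bounded under finite extensions of $k$, because $W\otimes\bar k$ has only finitely many tame $\bb Z/p$-covers. Indeed, by purity these pull back to \'etale covers of a smooth compactification of a fixed alteration. Passing to the limit, $C^t(W)/p$ is finite for every algebraic extension $k$ of $\bb F_p$.

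\begin{proposition}\label{prop_tame}
The group $Q/Q^0$ is finite.
\end{proposition}
\begin{proof}
By {\bf P3}, $\Pi_z$ contains a twist $H_z$ with $L_{H_z}=L_z$. For every twist $H\subset\Pi_z$ we have $\cl{H,z}\equiv[L_H:L_z]\cl{H_z,z}$ modulo $Q^0$. So the class $\epsilon_w$ of $\cl{H_z,z}$ in $Q/Q^0$ depends only on the closed point $w\in Z$ below $z$, and these classes generate $Q/Q^0$.

For an arbitrary point $w\in Z$, let $I\subset G$ be the inertia group of a point of $Y$ above it. Let $e(w)$ be the index of the image of $I$ in the inertia group of $K'/K$. Since fixed loci are closed, $e$ is a constructible function. If $w$ is closed and lies below $z$, then $L_z$ has residue field $k(w)$ and
\begin{equation}\label{eq_degree}
[L_z:K]=e(w)\,[k(w):k].
\end{equation}
Stratify $Z$ by finitely many smooth connected locally closed subvarieties $W$ on which $e$ is constant. It suffices to show that for each $W$ the map $w\mapsto\epsilon_w$ factors through $C^t(W)$.

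Let $(\Gamma,\Gamma^\circ,\bar g)$ define a relation. The map $\Gamma^\circ\to W$ extends to $\Gamma\to Z$, written $\gamma\mapsto w_\gamma$. Form $E_\Gamma$ over $K$, and choose a geometric point $y$ of $Y$ above the generic point of $\Gamma$. Let $\Delta$ be the stabiliser of $y$ in $G\times_{\Gal(K'/K)}\Gal_{E_\Gamma}$, and let $\Gal_E$ be the image of $\Delta$ in $\Gal_{E_\Gamma}$.

We claim that $[E:E_\Gamma]=e(W)$ and that $E$ has residue field $k(\Gamma)$. The inertia group $I_\Gamma$ of $E_\Gamma$ surjects onto that of $K'/K$. Moreover $G$ is transitive on the geometric fibers of $Y\to Z$. Hence $\Delta$ surjects onto the absolute Galois group of $k(\Gamma)$. An element of $I_\Gamma$ lies in $\Gal_E$ exactly when its image in $\Gal(K'/K)$ comes from the inertia group of $y$. This gives the degree. Finally $E$ lies in the maximal unramified extension of $K'(t)^h$, so its residue field is separable over $k(\Gamma)$, and hence equal to it.

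Put $E_\infty=E(t^{1/p^\infty})$. By {\bf P3}, the map $\Delta\to\Gal_E$ has a section over $\Gal_{E_\infty}$. This defines a twisted action fixing $y$. Lemma \ref{lem_points} gives a point of $U(E_\infty)$ specialising to the generic point of $\Gamma\to Z$. As before Lemma \ref{lem_move}, we obtain a $K$-curve $C\to X$ and a point $\eta$ with $e(\eta)=e(W)$. Choose $V$ small and mapping into $U$, and let $D_\gamma$ be as in Lemma \ref{lem_reciprocity}.

The points of $D_\gamma$ specialise to $w_\gamma$. If $\gamma\notin\Gamma^\circ$, then $D_\gamma$ has degree zero, so its class lies in $Q^0$. If $\gamma\in\Gamma^\circ$, then by \eqref{eq_degree} its class in $Q/Q^0$ is
$$\frac{\deg_KD_\gamma}{e(W)[k(w_\gamma):k]}\,\epsilon_{w_\gamma}=\ord_\gamma(\bar g)\,[k(\gamma):k(w_\gamma)]\,\epsilon_{w_\gamma}.$$
Since $\sum D_\gamma\in p\Pic(C)$, these classes sum to zero. This is the required relation.
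\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_tower} and \ref{thmA}]
By Propositions \ref{prop_Q0} and \ref{prop_tame}, $Q$ is generated by the closed points on the images of finitely many curves, together with finitely many further closed points. This is Theorem \ref{thm_tower}. Theorem \ref{thmA} follows by Proposition \ref{prop_reduction}.
\end{proof}

\section{The Iwasawa module of zero-cycles}\label{sec_iwasawa}
In this section $K$ is a finite extension of $\bb Q_p$, and $K_\infty/K$ is a Galois extension whose group $\Sigma$ is a $p$-adic Lie group with infinite inertia subgroup. By a theorem of Sen, $K_\infty$ is deeply ramified \cite[Thm.~2.13]{CG96}.

A discrete $p$-primary $\Sigma$-module is \emph{cofinitely generated} if its Pontryagin dual is finitely generated over the noetherian ring $\bb Z_p[[\Sigma]]$. These modules are stable under subquotients and extensions. Let $\Sigma_0\subset\Sigma$ be an open pro-$p$ subgroup. By Nakayama's lemma, $N$ is cofinitely generated if and only if $N[p]^{\Sigma_0}$ is finite.

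\begin{theorem}\label{thm_iwasawa}
Let $X$ be a $K$-variety and $r\geq1$.
\begin{enumerate}
\item The $\Sigma$-modules $\CH_0(X_{K_\infty})/p^r$ and $\CH_0(X_{K_\infty})\otimes\bb Q_p/\bb Z_p$ are cofinitely generated.
\item The group $(\CH_0(X_{K_\infty})/p^r)^\Sigma$ is finite. In particular, so is the image of $\CH_0(X)/p^r$ in it.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $F$ be a finite $\Gal_K$-module killed by $p$, and let $K_0$ be the fixed field of $\Sigma_0$. In the exact sequence
$$H^1(K_0,F)\to H^1(K_\infty,F)^{\Sigma_0}\to H^2(\Sigma_0,H^0(K_\infty,F))$$
the outer terms are finite. So $H^1(K_\infty,F)$ is cofinitely generated, and $H^2(K_\infty,F)=0$ by {\bf P3}. By the Hochschild--Serre spectral sequence, $H^2_{\text{\'et}}(C'_{K_\infty},\mu_p)$ is cofinitely generated for every smooth projective $K$-curve $C'$. Hence so is its submodule $\Pic(C'_{K_\infty})/p$.

By Theorem \ref{thmA}, $\CH_0(X_{K_\infty})/p$ is a quotient of $\CH_0(C_{K_\infty})/p$ for a closed subset $C$ of dimension at most one, which we may enlarge so that it is defined over $K$. Let $C'$ be the smooth compactification of the normalisation of the one-dimensional part of $C$. Then $\CH_0(C_{K_\infty})/p$ is an extension of a finite group by a quotient of $\Pic(C'_{K_\infty})/p$. Hence $\CH_0(X_{K_\infty})/p$ is cofinitely generated.

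For any abelian group $N$, the groups $p^iN/p^{i+1}N$ and $(N\otimes\bb Q_p/\bb Z_p)[p]$ are functorially quotients of $N/p$. This gives (i). The invariants of a cofinitely generated module killed by $p^r$ are finite, which gives (ii).
\end{proof}

\begin{remark}
Section \ref{sec_reductions} makes no use of deep ramification. Over a discretely valued field the argument breaks down at \eqref{eq_average}, and with it at Lemma \ref{lem_discs}: a wildly twisted open disc over such a field need not have a rational point or embed into $\bb P^1$. For this reason our method does not control the kernel of $\CH_0(X)/p^r\to\CH_0(X_{K_\infty})/p^r$.
\end{remark}

\end{document}
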